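\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sing}{\mathrm{Sing}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diverg}{div}

\title{The branching set in the one-sided two-phase Bernoulli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider minimizers of the Bernoulli functional with two ordered phases in dimension $N\ge2$. We prove that the set where the two free boundaries branch is $(N-2)$-rectifiable, and that it has locally finite $(N-2)$-dimensional Minkowski content away from the singular set, hence everywhere if $N\le6$. The exponent is optimal. We also prove that the singular two-phase set is rectifiable and has locally finite Minkowski content in its critical dimension. The proofs rest on a unique continuation theorem for nonlinear thin two-membrane problems, and on an entropy argument that replaces the usual Reifenberg-type covering.
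\end{abstract}

\noindent{\footnotesize\textbf{AMS-Subject Classification} 35R35, 35B60, 28A75}.

\tableofcontents

\section{Introduction}

\subsection{Branching in Bernoulli problems: an overview}

The free boundary of a minimizer of the one-phase functional $\int|\nabla u|^2+|\{u>0\}|$ is smooth outside a closed set of dimension at most $N-N^*$ \cite{AC,We}. Here $N^*$ is the lowest dimension that admits a singular minimizing cone. One has $5\le N^*\le7$ by \cite{JS,DJ}, and a recent preprint \cite{OA} shows that $N^*=7$. Edelen and Engelstein \cite{EE} proved that the singular set is rectifiable, with a Minkowski bound.

When a free boundary can touch another surface, there are also \emph{branch points}, at which the two surfaces separate tangentially. This happens in the classical two-phase problem \cite{DSV}, and for one phase confined by an obstacle \cite{CS}. The blow-up at such a point is flat, so it says nothing about the size of the branching set. Bounding this set is a unique continuation problem.

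Ferreri, Spolaor and Velichkov proved that in the plane branch points are isolated, both for an analytic obstacle \cite{FSV1} and for the classical two-phase problem \cite{FSV3}. In higher dimension they proved that the branching set has Hausdorff dimension at most $N-2$, provided that one of the two surfaces is analytic or that an analytic surface separates them \cite{FSV2}. The linear model for these questions is the thin obstacle problem. Its free boundary is $(N-2)$-rectifiable with locally finite Minkowski content, by Focardi and Spadaro \cite{FS}. This was extended in \cite{AFS} to coefficients in $W^{1,p}$, $p>N$.

\subsection{Statement of the problem}

Fix $\Lambda_u\ge\Lambda_v>0$ with $\Lambda_u+\Lambda_v=1$, and write $\Omega_u=\{u>0\}$, $\Omega_v=\{v>0\}$. A \emph{minimizer} is a pair $u\ge v\ge0$ in $H^1(B_1)$, $B_1\subset\R^N$, that minimizes
\[
\mathcal F(u,v;B_1)=\int_{B_1}\big(|\nabla u|^2+|\nabla v|^2\big)+\Lambda_u|\Omega_u\cap B_1|+\Lambda_v|\Omega_v\cap B_1|
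\]
among ordered pairs with the same boundary values. The problem was introduced by Ferreri and Velichkov \cite{FV}. They split the \emph{two-phase set} $\partial\Omega_u\cap\partial\Omega_v\cap B_1$ into a relatively open part $\Reg$, where the blow-ups are half-plane solutions, and the remainder $\Sing$. They proved that both free boundaries are $C^{1,1/2}$ near $\Reg$, that $\Sing=\emptyset$ if $N<N^*$, and that $\dim_{\cH}\Sing\le N-N^*$ otherwise.

These results do not describe the \emph{branching set}
\[
\cB=\big\{x\in\partial\Omega_u\cap\partial\Omega_v\cap B_1:\ \Omega_u\cap B_r(x)\ne\Omega_v\cap B_r(x)\text{ for all small }r>0\big\}.
\]
For $N=2$ it is locally finite, by a quasiconformal argument \cite{FSV1}. For $N\ge3$ we know of no bound on its dimension better than $N-1$. The theorem of \cite{FSV2} does not apply, since both surfaces are free and need not be $C^2$. The theorem of \cite{AFS} does not apply either, since the equation for their difference is only known to have H\"older coefficients.

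\subsection{Notations and main results}

We put $U=u/\sqrt{\Lambda_u}$, $V=v/\sqrt{\Lambda_v}$ and
\[
\cS=\big\{x\in\Reg:\ |\nabla U(x)|=1,\ \text{and }U\not\equiv V\text{ in every neighborhood of }x\big\}.
\]
A point of $\cB\cap\Reg$ is a limit of one-phase points, where $|\nabla U|=1$. Hence $\cB\subset\cS\cup\Sing$. We write $B_r(E)$ for the $r$-neighborhood of $E$ in $\R^N$, and we set $B_r^+=B_r\cap\{x_N>0\}$ and $B_r'=B_r\cap\{x_N=0\}$. A set is \emph{$k$-rectifiable} if countably many Lipschitz images of $\R^k$ cover it up to an $\cH^k$-null set.

\begin{theorem}\label{thm:main}
Let $(u,v)$ be a minimizer in $B_1\subset\R^N$, $N\ge2$.
\begin{enumerate}
\item[(A)] The sets $\cB$ and $\cS$ are $(N-2)$-rectifiable. For every compact $K\subset B_1\setminus\Sing$ there is $C$ such that
\[
|B_r(\cS\cap K)|\le Cr^2\qquad\text{for all }r\in(0,1).
\]
In particular $\cH^{N-2}(\cB\cap K)<\infty$. Near every point of $\Reg\setminus\cB$ the two free boundaries coincide and are analytic.
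\item[(B)] If $N\ge N^*$, then $\Sing$ is $(N-N^*)$-rectifiable. For every compact $K\subset B_1$ there is $C$ such that
\[
|B_r(\Sing\cap K)|\le Cr^{N^*}\qquad\text{for all }r\in(0,1).
\]
\end{enumerate}
\end{theorem}

The proofs do not use the value of $N^*$. By \cite{OA}, the exponent in (B) is $7$, and for $N\le6$ the estimate in (A) holds for every compact $K\subset B_1$.

The second result says that the two phases have a finite order of contact.

\begin{theorem}\label{thm:order}
There is a locally bounded function $\lambda:\cS\to[3/2,\infty)$ such that
\[
\|U-V\|_{L^2(B_r(x))}=r^{N/2+\lambda(x)+o(1)}\quad\text{as }r\to0,\qquad\text{for every }x\in\cS.
\]
Outside an $(N-3)$-rectifiable set, which is empty if $N=2$, the function $\lambda$ takes values in
\begin{equation}\label{eq:list}
\{2m-\tfrac12,\ 2m,\ 2m+1:\ m=1,2,\dots\}.
\end{equation}
\end{theorem}

Both exponents in Theorem \ref{thm:main} are optimal. For (B), take $U=V$ to be a singular minimizing cone of $\R^{N^*}$, extended constantly in the other variables. For (A) we prove the following.

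\begin{proposition}\label{prop:sharp}
For all $N\ge2$ and $\Lambda_u>\Lambda_v$ there is a minimizer with $\cH^{N-2}(\cB)>0$.
\end{proposition}

Theorems \ref{thm:main}(A) and \ref{thm:order} come from a result on nonlinear thin two-membrane problems. We write $F_N=\partial F/\partial p_N$.

\begin{theorem}\label{thm:thin}
Let $F$ be smooth with $D^2F>0$ on a convex open set $O\subset\R^N$, and let $\alpha\in(0,1)$. Let $\varphi,\psi\in C^{1,\alpha}_{\rm loc}(B_1^+\cup B_1')$ have gradients in $O$ and solve
\[
\diverg DF(\nabla\varphi)=\diverg DF(\nabla\psi)=0\quad\text{in }B_1^+.
\]
Put $w=\psi-\varphi$ and $q=F_N(\nabla\psi)-F_N(\nabla\varphi)$. Assume that $w\not\equiv0$ and that, for some constant $C_0$,
\begin{equation}\label{eq:thin}
w\ge0,\qquad q\le0,\qquad wq=0,\qquad|F_N(\nabla\varphi)|\le C_0|q|\qquad\text{on }B_1'.
\end{equation}
Then $S=\{x\in B_1':w(x)=q(x)=0\}$ is $(N-2)$-rectifiable, and $|B_r(S\cap K)|\le C_Kr^2$ for every compact $K\subset B_1$ and $r\in(0,1)$. Moreover
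\[
\|w\|_{L^2(x+B_r^+)}=r^{N/2+\lambda(x)+o(1)}\qquad\text{for every }x\in S,
\]
where $\lambda$ has the properties stated in Theorem \ref{thm:order}.
\end{theorem}

It also strengthens the dimension bound of \cite{FSV2}.

\begin{corollary}\label{cor:obstacle}
Let $u$ minimize the one-phase functional under the constraint $\Omega_u\subset\mathcal A$, where $\partial\mathcal A$ is analytic. Then the set of points at which $\partial\Omega_u$ branches from $\partial\mathcal A$ is $(N-2)$-rectifiable, with locally finite $(N-2)$-dimensional Minkowski content.
\end{corollary}

Two questions are left open. For $N\ge N^*$ we do not prove that $\cH^{N-2}(\cB)$ is finite near $\Sing$; there we only obtain rectifiability, and so $\sigma$-finiteness. We also do not treat the classical two-phase problem, in which the two hodograph functions solve different equations.

Section \ref{sec:doubling} contains the unique continuation argument and Section \ref{sec:size} the measure estimates. Each begins with an outline and with the sources of its ideas. Proposition \ref{prop:sharp} is proved in Section \ref{sec:sharp}.

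\section{Preliminaries}

\subsection{Properties of minimizers}

We use the following facts from \cite{FV}.
\begin{itemize}
\item[(P1)] The functions $u,v$ are locally Lipschitz, and harmonic where positive. If $x\in\overline{\Omega_u}$ and $B_r(x)\subset B_1$, then $\sup_{B_r(x)}u\ge cr$. The same holds for $v$. See \cite[Section 2.1]{FV}.
\item[(P2)] Every blow-up at a two-phase point has the form $(\Gamma_uG,\Gamma_vG)$. Here $\Gamma_u,\Gamma_v>0$, $\Gamma_u^2+\Gamma_v^2=1$, and $G$ is a one-homogeneous one-phase minimizer. See \cite[Section 2.2]{FV}.
\item[(P3)] There is $\eps_0>0$ with the following property. Suppose that $0$ is a two-phase point and that
\[
\Gamma_u(x\cdot\nu-\eps_0)^+\le u\le\Gamma_u(x\cdot\nu+\eps_0)^+,\qquad\Gamma_v(x\cdot\nu-\eps_0)^+\le v\le\Gamma_v(x\cdot\nu+\eps_0)^+
\]
in $B_1$, with $|\nu|=1$ and $\Gamma_u,\Gamma_v$ as in (P2). Then $0\in\Reg$. See \cite[Theorem 3.6]{FV}.
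\item[(P4)] Near a point of $\Reg$, in suitable coordinates, $\Omega_u=\{x_N>f_u(x')\}$ and $\Omega_v=\{x_N>f_v(x')\}$, where $f_u\le f_v$ are $C^{1,\alpha}$. See \cite[Theorem 1.1]{FV}. By Schauder theory and Hopf's lemma, $u$ and $v$ are $C^{1,\alpha}$ up to these graphs, with $\partial_Nu,\partial_Nv>0$.
\end{itemize}
In the setting of (P4), the free boundary conditions read
\begin{equation}\label{eq:bc}
\Lambda_u(1-|\nabla U|^2)(x',f_u(x'))=-\Lambda_v(1-|\nabla V|^2)(x',f_v(x'))\ge0,
\end{equation}
and both sides vanish where $f_u<f_v$. The sign can be seen as follows. If $\Omega_{\tilde v}\subset\Omega_{\tilde u}$, then $(\max(\tilde u,\tilde v),\min(\tilde u,\tilde v))$ is an ordered pair with the same energy as $(\tilde u,\tilde v)$. So domain variations of $u$ alone that enlarge $\Omega_u$ are admissible.

\subsection{The hodograph transform}\label{sec:hodo}

The following reduction is taken from \cite{FSV1}. Let $0\in\Reg$, and define $\varphi,\psi$ on a small half-ball by
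\[
U(y',y_N+\varphi(y))=y_N,\qquad V(y',y_N+\psi(y))=y_N.
\]
Then $\varphi=f_u$ and $\psi=f_v$ on $\{y_N=0\}$. The function
\[
F(p)=\frac{|p|^2}{2(1+p_N)}
\]
is analytic with $D^2F>0$ on $\{p_N>-1\}$. Differentiating the definition of $\varphi$ gives
\begin{equation}\label{eq:DF}
DF(\nabla\varphi)=\Big(-\nabla'U,\ \tfrac12(1-|\nabla U|^2)\Big),\qquad\diverg DF(\nabla\varphi)=-\Delta U=0,
\end{equation}
where the derivatives of $U$ are evaluated at $(y',y_N+\varphi(y))$. The same formulas hold for $\psi$ and $V$.

By \eqref{eq:bc} we have $\Lambda_uF_N(\nabla\varphi)+\Lambda_vF_N(\nabla\psi)=0$ on $\{y_N=0\}$, that is, $F_N(\nabla\varphi)=-\Lambda_vq$. It follows that \eqref{eq:thin} holds. Moreover, the map $y'\mapsto(y',f_u(y'))$ sends $S$ onto the set of two-phase points at which $|\nabla U|=1$.

\subsection{The frequency formula}

Let $A$ be a symmetric, uniformly elliptic matrix field on $B_R^+$. We call $z\in H^1(B_R^+)$ an \emph{$A$-solution} if $z\ge0$ on $B_R'$ and $z$ minimizes $\int A\nabla z\cdot\nabla z$ among the functions that are nonnegative on $B_R'$ and equal to $z$ on $\partial B_R\cap\{x_N>0\}$.

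Such functions satisfy Caccioppoli's inequality. If $\bar z$ is the $\bar A$-solution with the same boundary values, then adding the two variational inequalities gives
\begin{equation}\label{eq:stab}
\|z-\bar z\|_{H^1(B_R^+)}\le C\|A-\bar A\|_{L^\infty}\|\nabla z\|_{L^2(B_R^+)}.
\end{equation}
We recall that a nonzero homogeneous $I$-solution of degree $\lambda>1$ has $\lambda\ge3/2$ \cite{ACS}. If it depends only on $x_N$ and one other variable, then $\lambda$ belongs to the set \eqref{eq:list}; see \cite{FS}.

The next lemma is a version of the frequency formula of \cite{GL,GS}, with a weight as in \cite{Ku}. We include the proof because the size of the errors matters.

\begin{lemma}\label{lem:freq}
Let $R\le2$ and $A(0)=I$. Assume that $|\nabla A|\le\eps$ in $B_R^+$ with $\eps$ small, and that $a_{iN}=0$ on $B_R'$ for $i<N$. Let $z\not\equiv0$ be an $A$-solution, and set
\[
\mu=\frac{Ax\cdot x}{|x|^2},\qquad Z=\frac{Ax}\mu,\qquad H(r)=\int_{B_r^+}\mu z^2,\qquad\cN(r)=\frac1{H(r)}\int_{B_r^+}\mu z\,Z\cdot\nabla z.
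\]
Then $H>0$ and $\cN\ge0$ on $(0,R)$, and
\begin{equation}\label{eq:freq}
\frac{rH'}H=N+2\cN+O(\eps r),\qquad r\cN'=\frac2H\int_{B_r^+}\mu(Z\cdot\nabla z-\cN z)^2+O(\eps r)\cN.
\end{equation}
\end{lemma}

\begin{proof}
We have $Z\cdot x=|x|^2$, $DZ=I+O(\eps|x|)$, and $Z_N=0$ on $B_R'$. Put
\[
D(r)=\int_{B_r^+}(r^2-|x|^2)A\nabla z\cdot\nabla z.
\]
The variations $z\,(1+t(r^2-|x|^2)^+)$ give $D=2\int_{B_r^+}\mu z\,Z\cdot\nabla z$. Hence $\cN=D/(2H)\ge0$ wherever $H>0$. The divergence theorem gives
\[
rH'=\int_{B_r^+}\diverg(z^2Ax)=D+(N+O(\eps r))H.
\]
The Lipschitz field $(r^2-|x|^2)^+Z$ is tangent to $B_R'$. The corresponding inner variation gives
\[
(N-2+O(\eps r))D-2\int_{B_r^+}|x|^2A\nabla z\cdot\nabla z+4\int_{B_r^+}\mu(Z\cdot\nabla z)^2=0.
\]
Since $rD'=2D+2\int_{B_r^+}|x|^2A\nabla z\cdot\nabla z$, we obtain
\[
rD'=(N+O(\eps r))D+4\int_{B_r^+}\mu(Z\cdot\nabla z)^2.
\]
This proves \eqref{eq:freq} wherever $H>0$. In particular $e^{C\eps r}\cN$ is nondecreasing there. So $\log H$ cannot tend to $-\infty$ as $r$ decreases to a positive radius, and $H>0$ on $(0,R)$.
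\end{proof}

\begin{lemma}\label{lem:three}
For every $\tau\in(0,1/10)$ there are $\eps_\tau,C_\tau>0$ with the following property. Let $A(0)=I$ and $\|A-I\|_{C^2(B^+_{e^{-\tau}})}\le\eps\le\eps_\tau$. Let $z$ be an $A$-solution in $B^+_{e^{-\tau}}$, and put $m_j=\|z\|_{L^2(B^+_{e^{-j\tau}})}$. If $m_2>0$, then $m_4>0$ and
\[
\log\frac{m_3}{m_4}\le(1+C_\tau\eps)\log\frac{m_2}{m_3}.
\]
\end{lemma}

\begin{proof}
We use a change of variables that goes back to Uraltseva. Let $b_i(x')=a_{iN}(x',0)/a_{NN}(x',0)$ for $i<N$, and $\Phi(x)=(x'-x_Nb(x'),x_N)$. Then
\[
\|\Phi-\mathrm{id}\|_{C^2}\le C\eps,\qquad D\Phi(0)=I,\qquad|\Phi(x)|=(1+O(\eps))|x|.
\]
In $B_R^+$, $R=e^{-3\tau/2}$, the function $z\circ\Phi^{-1}$ is a solution for the matrix $(D\Phi\,A\,D\Phi^T/\det D\Phi)\circ\Phi^{-1}$. This matrix satisfies the assumptions of Lemma \ref{lem:freq}, with $C\eps$ in place of $\eps$.

Let $H$ be the height of $z\circ\Phi^{-1}$, and let $g(s)=\log H(e^s)$. By \eqref{eq:freq},
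\begin{equation}\label{eq:convex}
1\le g'(s)\le(1+C\eps)\,g'(t)\qquad\text{for }s\le t.
\end{equation}
Changing variables, we also have
\[
e^{-C\eps}H(e^{-C\eps}r)\le\|z\|^2_{L^2(B_r^+)}\le e^{C\eps}H(e^{C\eps}r)\qquad\text{for }r\le e^{-2\tau}.
\]
Since $g'\ge1$, there are $s_j=-j\tau+O(\eps)$ with $g(s_j)=2\log m_j$, for $j=2,3,4$. It remains to use \eqref{eq:convex} to compare the mean slopes of $g$ on $[s_4,s_3]$ and on $[s_3,s_2]$.
\end{proof}

\section{Finite order of contact}\label{sec:doubling}

Throughout this section $\varphi,\psi$ are as in Theorem \ref{thm:thin}. The difference $w$ solves a thin obstacle problem with H\"older coefficients, a class in which unique continuation fails. The way out is that the coefficients are smooth up to an error controlled by $w$ itself. We proceed as follows.
\begin{itemize}
\item[(i)] An interior argument shows that $w$ cannot decay faster than $\exp(-r^{-\kappa_0})$, for some $\kappa_0$.
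\item[(ii)] At each scale, $w$ is close to a solution with smooth coefficients, and the error is superlinear in $w$. The smooth comparison function plays, at a single scale, the role of Almgren's center manifold; compare \cite{FSV2}.
\item[(iii)] By (i), there is a scale at which the doubling index is small compared with $|\log\|w\||$. From that scale on, the error in (ii) is negligible, and Lemma \ref{lem:three} keeps the doubling index bounded.
\item[(iv)] Once doubling is known, H\"older coefficients suffice for an almost monotone frequency, as in \cite{JPS}.
\end{itemize}

\subsection{Normalization and a rough lower bound}

Let $A=\int_0^1D^2F(\nabla\varphi+t\nabla w)\,dt$. Then $\diverg(A\nabla w)=0$ and $q=e_N\cdot A\nabla w$. So \eqref{eq:thin} says that $w$ is an $A$-solution in every smaller half-ball. The matrix $A$ is $C^{0,\alpha}$ up to $B_1'$ and smooth in $B_1^+$. By interior unique continuation \cite{GL}, $w$ vanishes on no open set. Since $w\ge0$ on $B_1'$, at every $x\in S$ we have
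\[
w(x)=0,\qquad\nabla w(x)=0,\qquad F_N(\nabla\varphi(x))=0.
\]

Theorem \ref{thm:thin} is local, so we translate a given point of $S$ to the origin and dilate. We may then assume that $\varphi,\psi\in C^{1,\alpha}(\overline{B_1^+})$, and that their gradients lie in a small ball around $\nabla\varphi(0)$. Modifying $F$ outside this ball, we may assume that $F$ is uniformly convex on $\R^N$, and that its derivatives of each order $\ge2$ are bounded. Below, $x\in S\cap B_{1/2}$ and $r$ is small. Constants may depend on $F,\varphi,\psi$, but not on $x$ or $r$.

Write $A(x)=L_xL_x^T$, with $L_x$ upper triangular with positive diagonal. Then $L_x$ is continuous in $x$ and maps $\{x_N>0\}$ onto itself. With $p_x=\nabla\varphi(x)$, set
\begin{gather*}
\varphi_{x,r}(\xi)=\frac{\varphi(x+rL_x\xi)-\varphi(x)}r-p_x\cdot L_x\xi,\qquad w_{x,r}(\xi)=\frac{w(x+rL_x\xi)}r,\\
F^x(p)=F(p_x+L_x^{-T}p)-F(p_x)-DF(p_x)\cdot L_x^{-T}p.
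\end{gather*}
Since $F_N(p_x)=0$, the pair $(\varphi_{x,r},\varphi_{x,r}+w_{x,r})$ satisfies the assumptions of Theorem \ref{thm:thin} for $F^x$. Moreover $F^x(0)=0$, $DF^x(0)=0$ and $D^2F^x(0)=I$. The corresponding matrix $A_{x,r}$ satisfies $A_{x,r}(0)=I$, and
\begin{equation}\label{eq:small}
\|\varphi_{x,r}\|_{C^{1,\alpha}(B_2^+)}+\|w_{x,r}\|_{C^{1,\alpha}(B_2^+)}+\|A_{x,r}-I\|_{L^\infty(B_2^+)}\le Cr^\alpha.
\end{equation}
We measure the size of $w$ by
\[
h_x(r)=\|w_{x,r}\|_{L^2(B_1^+)},\qquad\text{so that}\qquad\|w_{x,r}\|_{L^2(B_s^+)}=s^{1+N/2}h_x(sr).
\]
By the above, $0<h_x(r)\le Cr^\alpha$.

\begin{lemma}\label{lem:rough}
There is $\kappa_0>0$ such that $h_0(r)\ge\exp(-Cr^{-\kappa_0})$ for all small $r$.
\end{lemma}

\begin{proof}
Interior estimates give $|\nabla A|\le C/x_N$ in $B_{1/2}^+$. Let $\rho_j=\frac14(\frac9{10})^j$ and $D_j=B_{\rho_j/8}(\rho_je_N)$. Then $D_j\subset B_{\rho_{j+1}/4}(\rho_{j+1}e_N)$. We apply the three-ball inequality for Lipschitz coefficients \cite{ARRV} in $B_{\rho_{j+1}/2}(\rho_{j+1}e_N)$. Since $w$ is bounded, it gives
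\[
\|w\|_{L^2(D_j)}\le C\|w\|_{L^2(D_{j+1})}^\beta,
\]
with $C$ and $\beta\in(0,1)$ independent of $j$. As $w\not\equiv0$ in $D_0$, iteration yields $-\log\|w\|_{L^2(D_j)}\le C\beta^{-j}$. Finally, $D_j\subset B^+_{2\rho_j}$.
\end{proof}

\subsection{Approximation with smooth coefficients}

\begin{lemma}\label{lem:approx}
There is $\theta=\theta(N,\alpha)\in(0,1)$ with the following property. Let $\tau\in(0,1/10)$, and let $r$ be small depending on $\tau$. Then in $B^+_{e^{-\tau}}$ there are a matrix field $\bar A$ and an $\bar A$-solution $z$ such that
\[
\bar A(0)=I,\qquad\|\bar A-I\|_{C^2}\le C_\tau r^\alpha,\qquad\|w_{x,r}-z\|_{L^2}\le C_\tau h_x(r)^{1+\theta}.
\]
\end{lemma}

\begin{proof}
We write $\varphi,w,A,F,h$ for $\varphi_{x,r},w_{x,r},A_{x,r},F^x,h_x(r)$. Interpolation between $L^2$ and $C^{1,\alpha}$ gives $\|\nabla w\|_{L^\infty(B_1^+)}\le Ch^{\theta_1}$, with $\theta_1=\theta_1(N,\alpha)\in(0,1)$. By \eqref{eq:thin}, $|F_N(\nabla\varphi)|\le Ch^{\theta_1}$ on $B_1'$.

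Let $\zeta$ minimize $\int_{B_1^+}F(\nabla\zeta)$ subject only to $\zeta=\varphi$ on $\partial B_1\cap\{x_N>0\}$. By uniform convexity,
\[
c\int_{B_1^+}|\nabla(\varphi-\zeta)|^2\le\int_{B_1^+}\big(DF(\nabla\varphi)-DF(\nabla\zeta)\big)\cdot\nabla(\varphi-\zeta)=-\int_{B_1'}F_N(\nabla\varphi)(\varphi-\zeta).
\]
The trace inequality then gives $\|\nabla(\varphi-\zeta)\|_{L^2(B_1^+)}\le Ch^{\theta_1}$.

By minimality and \eqref{eq:small}, $\|\nabla\zeta\|_{L^2(B_1^+)}\le Cr^\alpha$. The function $\zeta$ solves a smooth uniformly elliptic equation with the natural boundary condition on $B_1'$. By the classical theory \cite{LU} (De Giorgi's theorem for the tangential derivatives, then Schauder estimates), its derivatives in smaller half-balls are bounded uniformly in $x$ and $r$. Since $DF(0)=0$, it also solves the linear homogeneous conormal problem with matrix $\int_0^1D^2F(t\nabla\zeta)\,dt$. Therefore
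\[
\|\nabla\zeta\|_{C^2(B^+_{e^{-\tau}})}\le C_\tau\|\nabla\zeta\|_{L^2(B_1^+)}\le C_\tau r^\alpha.
\]
Interpolation between $L^2$ and $C^{0,\alpha}$ now gives $|\nabla(\varphi-\zeta)|\le C_\tau h^\theta$ in $B^+_{e^{-\tau}}$, with $\theta=\theta(N,\alpha)\in(0,\theta_1)$.

Put $\bar A=D^2F(\nabla\zeta)-D^2F(\nabla\zeta(0))+I$. It has the first two properties. Since $\nabla\varphi(0)=0$ and $|A-D^2F(\nabla\varphi)|\le C|\nabla w|$, we also have $|A-\bar A|\le C_\tau h^\theta$ in $B^+_{e^{-\tau}}$. Let $z$ be the $\bar A$-solution in this half-ball with the boundary values of $w$. By \eqref{eq:stab} and Caccioppoli's inequality,
\[
\|w-z\|_{L^2(B^+_{e^{-\tau}})}\le C_\tau h^\theta\|\nabla w\|_{L^2(B^+_{e^{-\tau}})}\le C_\tau h^{1+\theta}.\qedhere
\]
\end{proof}

\subsection{The doubling estimate}

\begin{proposition}\label{prop:doubling}
There are $\delta,\bar r,\kappa,C>0$ such that, for every $x\in S_\delta:=S\cap\overline{B_\delta}$,
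\[
\|w_{x,r}\|_{L^2(B_R^+)}\le CR^\kappa h_x(r)\qquad\text{whenever }1\le R\le\bar r/r.
\]
\end{proposition}

\begin{proof}
Let $b=1+N/2$, $c_1=\alpha/(\alpha+2b)$ and $\eta=\theta c_1/20$. These numbers do not depend on $\tau$. So we can fix $\tau\in(0,1/10)$ with
\begin{equation}\label{eq:tau}
e^{3\kappa_0\tau}<1+\eta/2.
\end{equation}
From now on, constants may depend on $\tau$. Put
\[
r_k=e^{-k\tau},\qquad a_k=-\log h_x(r_k),\qquad d_k=a_{k+1}-a_k+b\tau.
\]
Then $d_k\ge0$ is the logarithm of the ratio between the $L^2$ norms of $w_{x,r_k}$ on $B_1^+$ and on $B^+_{e^{-\tau}}$. It suffices to bound $d_k$ uniformly for large $k$ and for $x$ near $0$.

Below, ``large'' means larger than a number that does not depend on $x$. Since $h_x(r)\le Cr^\alpha$, we have $a_k\ge\alpha k\tau/2$ for large $k$. Since $d_i\ge0$, we have $a_j\le a_k+bk\tau$ for $j\le k$. Therefore
\begin{equation}\label{eq:ak}
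a_k\ge c_1a_j\qquad\text{for large $j$ and all }k\ge j.
\end{equation}

\emph{Step 1: one scale.} Let $\gamma=\alpha\theta/4$. We claim that if $k$ is large, $M\ge1$, and
\[
d_k,d_{k+1},d_{k+2}\le M,\qquad10M\le\theta a_k,
\]
then
\begin{equation}\label{eq:step}
1+d_{k+3}\le(1+Cr_k^\gamma)(1+d_{k+2}).
\end{equation}
Neither $C$ nor the threshold for $k$ depends on $M$.

Let $z$ be given by Lemma \ref{lem:approx} with $r=r_k$. Denote by $m_j$ and $\bar m_j$ the $L^2$ norms of $w_{x,r_k}$ and of $z$ on $B^+_{e^{-j\tau}}$. Then $m_0=e^{-a_k}$ and $\log(m_j/m_{j+1})=d_{k+j}$. For $j\ge1$,
\[
|m_j-\bar m_j|\le Cm_0e^{-\theta a_k}\le Cr_k^\gamma\,m_0e^{-5M}.
\]
Since $m_2\ge m_3\ge m_0e^{-3M}$, we get $\bar m_j=(1+O(r_k^\gamma))m_j$ for $j=2,3$. Lemma \ref{lem:three} then gives
\[
\log\frac{\bar m_3}{\bar m_4}\le(1+Cr_k^\alpha)(d_{k+2}+Cr_k^\gamma)\le2M.
\]
So $\bar m_4\ge\frac12m_0e^{-5M}$, and hence $m_4=(1+O(r_k^\gamma))\bar m_4$. The last display now gives \eqref{eq:step}.

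\emph{Step 2: a starting scale.} At $x=0$ there are infinitely many $k$ such that
\begin{equation}\label{eq:start}
1+d_k+d_{k+1}+d_{k+2}<\eta a_k.
\end{equation}
Indeed, the left-hand side equals $1+3b\tau+a_{k+3}-a_k$, and $a_k\to\infty$. If \eqref{eq:start} failed for all large $k$, we would eventually have $a_{k+3}\ge(1+\eta/2)a_k$. But $a_k\le Ce^{\kappa_0k\tau}$ by Lemma \ref{lem:rough}, and this contradicts \eqref{eq:tau}.

Fix a large $k_0$ that satisfies \eqref{eq:start} and $\prod_{k\ge k_0}(1+Cr_k^\gamma)\le2$. By continuity in $x$, there is $\delta>0$ such that \eqref{eq:start} holds with $k=k_0$ for every $x\in S_\delta$.

\emph{Step 3: induction.} For $x\in S_\delta$, let $M=2(1+d_{k_0}+d_{k_0+1}+d_{k_0+2})$. This is a continuous, hence bounded, function of $x$. By \eqref{eq:start} and \eqref{eq:ak},
\[
10M\le\theta c_1a_{k_0}\le\theta a_k\qquad\text{for all }k\ge k_0.
\]
Suppose that $d_{k_0},\dots,d_{k+2}\le M$. Then \eqref{eq:step} holds at each of the indices $k_0,\dots,k$, so that $1+d_{k+3}\le2(1+d_{k_0+2})\le M$. By induction, $d_k\le M$ for all $k\ge k_0$.
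\end{proof}

\subsection{Almost monotonicity and blow-up}

For $x\in S_\delta$ put $W_{x,r}=w_{x,r}/h_x(r)$. Writing $W=W_{x,r}$, define
\[
\cN_x(r)=\int_{B_1^+}W\,\xi\cdot\nabla W,\qquad\omega_x(r)=\int_{B_1^+}\big(\xi\cdot\nabla W-\cN_x(r)W\big)^2.
\]
Differentiating under the integral sign, we find
\begin{equation}\label{eq:logh}
r\,\frac d{dr}\log h_x(r)=\cN_x(r)-1.
\end{equation}

\begin{proposition}\label{prop:mono}
There are $r_*,C>0$ such that the following hold for $x\in S_\delta$ and $r\le r_*$.
\begin{itemize}
\item[(i)] $\|W_{x,r}\|_{H^1(B_2^+)}\le C$, $\ \omega_x(r)\le C$, and $\int_0^{r_*}\omega_x(s)\,\frac{ds}s\le C$.
\item[(ii)] $\|W_{x,r}\|_{L^2(B_s^+)}\le Cs^{N/2+1+\alpha}$ for $s\le1$.
\item[(iii)] The limit $\lambda(x)=\cN_x(0^+)$ exists and lies in $[3/2,C]$, and $h_x(r)=r^{\lambda(x)-1+o(1)}$. Every weak limit of $W_{x,r}$ in $H^1(B_1^+)$, as $r\to0$, is a nonzero $\lambda(x)$-homogeneous $I$-solution.
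\end{itemize}
\end{proposition}

\begin{proof}
The $H^1$ bound follows from Proposition \ref{prop:doubling} and Caccioppoli's inequality. It implies that $\cN_x$ and $\omega_x$ are bounded.

Let $z$ be the $I$-solution in $B_2^+$ with the boundary values of $W=W_{x,r}$. By \eqref{eq:stab} and \eqref{eq:small}, $\|W-z\|_{H^1(B_2^+)}\le Cr^\alpha$. So the frequency $\cN$ of $z$ satisfies $\cN(s)=\cN_x(sr)+O(r^\alpha)$ for $s\in[1,2]$. By Lemma \ref{lem:freq} with $\eps=0$, $\cN$ is nondecreasing, and
\[
\cN(2)-\cN(1)\ge c\min_{t\in\R}\int_{B_1^+}(\xi\cdot\nabla z-tz)^2=c\int_{B_1^+}(\xi\cdot\nabla z-\cN(1)z)^2.
\]
Returning to $W$, we obtain
\[
\omega_x(r)\le C\big(\cN_x(2r)-\cN_x(r)+Cr^\alpha\big),\qquad\cN_x(s)\le\cN_x(2r)+Cr^\alpha\quad\text{for }s\in[r,2r].
\]
We integrate the first inequality against $dr/r$. The differences telescope and $\cN_x$ is bounded, which completes (i). Iterating the second inequality over dyadic scales gives
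\[
\cN_x(s)\le\cN_x(r)+Cr^\alpha\qquad\text{for all }s\le r.
\]
Hence $\lambda(x)$ exists, and $h_x(r)=r^{\lambda(x)-1+o(1)}$ by \eqref{eq:logh}. Since $h_x(r)\le Cr^\alpha$, we have $\lambda(x)\ge1+\alpha$, and so $\cN_x(r)\ge1+\alpha-Cr^\alpha$. Integrating \eqref{eq:logh} gives (ii).

Finally, let $z_0$ be a weak limit of $W_{x,r}$ as $r\to0$. It is also a limit of the comparison functions $z$, so it is an $I$-solution in $B_1^+$. By \eqref{eq:logh} and strong $L^2$ convergence, $\|z_0\|_{L^2(B_s^+)}=s^{N/2+\lambda(x)}$ for $s\le1$. By Lemma \ref{lem:freq}, the frequency of $z_0$ is identically $\lambda(x)$, and $z_0$ is $\lambda(x)$-homogeneous. As $\lambda(x)>1$, it follows that $\lambda(x)\ge3/2$.
\end{proof}

\section{Size and rectifiability}\label{sec:size}

Here we turn Proposition \ref{prop:mono}(i) into measure estimates. The guiding principle, that points around which a solution is almost homogeneous lie near a plane, is due to Naber and Valtorta \cite{NV}. It was adapted to frequency functions in \cite{DMSV,FS}, and to the Weiss energy in \cite{EE}. Those papers conclude with a discrete Reifenberg theorem and a covering argument. We proceed as follows.
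\begin{itemize}
\item[(i)] We prove a packing estimate by following the entropy of a discrete measure along the heat flow. The two identities we use are classical; see \cite{Vi}. Entropy along the heat flow is also used in \cite{DGPR}, for measures that satisfy a differential constraint.
\item[(ii)] We verify the hypothesis of this estimate for the set $S$.
\item[(iii)] We verify it for $\Sing$, with the Weiss energy in place of the frequency.
\end{itemize}

\subsection{A packing estimate}

\begin{proposition}\label{prop:entropy}
Let $0\le k<n$ be integers, and let $E\subset\R^n$ be compact with diameter at most $\ell$. Let $\omega:E\times(0,\ell]\to[0,M]$ be a Borel function such that
\[
\int_0^\ell\omega(x,s)\,\frac{ds}s\le M\qquad\text{for every }x\in E.
\]
Let $\kappa\ge0$. Assume that for every $y\in E$ and $\rho\in(0,\ell]$ there is an affine $k$-plane $\Pi=\Pi(y,\rho)$ such that
\begin{equation}\label{eq:planes}
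\dist(x,\Pi)^2\le\rho^2\Big(\frac s\rho\Big)^\kappa\omega(x,s)\qquad\text{whenever }x\in E\text{ and }\max(\rho,|x-y|)\le s\le\ell.
\end{equation}
Then, for $0<\delta\le\ell$, every $\delta$-separated subset of $E$ has at most $C(n,\kappa,M)(\ell/\delta)^k$ points. Moreover, $E$ is $k$-rectifiable.
\end{proposition}

\begin{proof}
By scaling, assume $\ell=1$. Let $E_0\subset E$ be $\delta$-separated, with $m$ points. Let $\mathsf X$ be uniformly distributed on $E_0$, and let $\mathsf Z$ be an independent standard Gaussian vector in $\R^n$. The density $p_t$ of $\mathsf Y=\mathsf X+\sqrt t\,\mathsf Z$ solves $\partial_tp=\frac12\Delta p$. It is a finite sum of Gaussians, which justifies the integrations by parts below.

\emph{Step 1: the entropy inequality.} Put
\[
f=\log p,\qquad\mathrm{Ent}(t)=-\int pf,\qquad J(t)=\int p|\nabla f|^2=-\int p\,\Delta f.
\]
From $\partial_tf=\frac12(\Delta f+|\nabla f|^2)$ and Bochner's formula one obtains
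\[
\mathrm{Ent}'=\tfrac12J,\qquad J'=-\int p\,|D^2f|^2.
\]
Let $\Sigma(y)$ be $1/t$ times the covariance matrix of $\mathsf X$ given $\mathsf Y=y$. Differentiating $f$ twice gives $tD^2f=\Sigma-I$. So the function $j(t)=tJ(t)=n-\E\operatorname{tr}\Sigma(\mathsf Y)$ satisfies
\[
0\le j\le n,\qquad tj'=j-\E|I-\Sigma(\mathsf Y)|^2.
\]
Let $\sigma(y)$ be the sum of the $n-k$ smallest eigenvalues of $\Sigma(y)$, and let $e(t)=\E\,\sigma(\mathsf Y)$. Since $(1-a)^2\ge1-2a$, we have $|I-\Sigma|^2\ge n-k-2\sigma$. Therefore
\[
j\ge n-k+tj'-2e.
\]
Integrating against $dt/(2t)$ over $[\delta^2,1]$, we get
\[
\mathrm{Ent}(1)-\mathrm{Ent}(\delta^2)\ge(n-k)\log\frac1\delta-\frac n2-\int_0^1e(t)\,\frac{dt}t.
\]
We have $\mathrm{Ent}(1)\le C(n)$, because $E$ has diameter at most $1$. Since $E_0$ is $\delta$-separated, $p_{\delta^2}\le C(n)/(m\delta^n)$, and so $\mathrm{Ent}(\delta^2)\ge\log(m\delta^n)-C(n)$. Hence
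\begin{equation}\label{eq:count}
\log(m\delta^k)\le C(n)+\int_0^1e(t)\,\frac{dt}t.
\end{equation}

\emph{Step 2: the error term.} For every affine $k$-plane $\Pi$,
\[
t\,\sigma(y)\le\E\big[\dist(\mathsf X,\Pi)^2\mid\mathsf Y=y\big].
\]
We choose $\Pi=\Pi(y^*,\sqrt t)$, where $y^*$ is a point of $E_0$ nearest to $y$. Note that $|\mathsf X-\mathsf Y^*|\le2|\mathsf X-\mathsf Y|=2\sqrt t\,|\mathsf Z|$. So, with $\mathsf R=1+2|\mathsf Z|$, we may take $s=\min(1,\mathsf R\sqrt t)$ in \eqref{eq:planes}. This gives
\[
e(t)\le\E\Big[\mathsf R^\kappa\,\omega\big(\mathsf X,\min(1,\mathsf R\sqrt t)\big)\Big].
\]
Integrating first in $t$, we find
\[
\int_0^1e(t)\,\frac{dt}t\le2M\,\E\big[\mathsf R^\kappa(1+\log\mathsf R)\big]\le C(n,\kappa)M.
\]
Together with \eqref{eq:count}, this proves the packing bound.

\emph{Step 3: rectifiability.} If $k=0$, then $E$ is finite. Let $k\ge1$. The hypotheses are inherited by compact subsets of $E$, with any smaller $\ell$ that bounds their diameter. So $\nu=\cH^k|_E$ is a finite measure with $\nu(B_\rho(x))\le C\rho^k$. By \eqref{eq:planes} with $s=\rho$,
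\[
\beta(y,\rho)^2:=\inf_\Pi\frac1{\rho^{k+2}}\int_{B_\rho(y)}\dist(x,\Pi)^2\,d\nu(x)\le\frac1{\rho^k}\int_{B_\rho(y)}\omega(x,\rho)\,d\nu(x).
\]
Fubini's theorem gives $\int\!\int_0^1\beta(y,\rho)^2\frac{d\rho}\rho\,d\nu(y)\le CM\nu(E)$. By a theorem of Azzam and Tolsa \cite{AT}, a finite measure is $k$-rectifiable if, almost everywhere, its upper $k$-density is positive and finite and $\int_0^1\beta^2\,\frac{d\rho}\rho<\infty$. The density condition always holds for $\cH^k$ restricted to a set of finite measure.
\end{proof}

The planes will come from the following remark.

\begin{lemma}\label{lem:linear}
Let $T$ be a linear map from $\R^n$ into a Hilbert space, with singular values $\sigma_1\ge\dots\ge\sigma_n$ and $\sigma_{n-k}>0$. For every vector $g$ there is an affine $k$-plane $\Pi$ such that
\[
\dist(a,\Pi)\le\sigma_{n-k}^{-1}\|Ta-g\|\qquad\text{for all }a\in\R^n.
\]
\end{lemma}

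\begin{proof}
Choose orthonormal systems with $Ta_i=\sigma_ig_i$ for $i\le n-k$, as in the singular value decomposition. Let $\Pi=\{a:\sigma_i\,a\cdot a_i=\langle g,g_i\rangle\text{ for }i\le n-k\}$. Then $\dist(a,\Pi)^2=\sum_{i\le n-k}\sigma_i^{-2}\langle Ta-g,g_i\rangle^2$.
\end{proof}

\subsection{Proof of the estimates on the branching set}

We return to the setting of Section \ref{sec:doubling}, and identify $\R^{N-1}$ with $\{x_N=0\}$. For $y\in S_\delta$ and $\rho\le r_*$, let $P$ be the orthogonal projection of $L^2(B_1^+)$ onto the orthogonal complement of $W_{y,\rho}$. Let $\sigma_1(y,\rho)\ge\sigma_2(y,\rho)\ge\cdots$ be the singular values of
\[
T:\R^{N-1}\to L^2(B_1^+),\qquad Ta=P(a\cdot\nabla W_{y,\rho}).
\]

\begin{lemma}\label{lem:sigma}
There is $c>0$ such that $\sigma_1(y,\rho)\ge c$ for all $y\in S_\delta$ and $\rho\le c$.
\end{lemma}

\begin{proof}
Otherwise there are $y_j\in S_\delta$ and $\rho_j\to0$ with $\sigma_1(y_j,\rho_j)\to0$. A subsequence of $W_{y_j,\rho_j}$ converges, weakly in $H^1(B_1^+)$ and strongly in $L^2$, to a harmonic function $z$ of norm one. It satisfies $\partial_iz=b_iz$ for $i<N$, with constants $b_i$. Thus $z=e^{b\cdot\xi'}g(\xi_N)$, where $g''=-|b|^2g$. Proposition \ref{prop:mono}(ii) forces $g(0)=g'(0)=0$. So $z=0$, a contradiction.
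\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
The rate of vanishing, and the bounds on $\lambda$, are given by Proposition \ref{prop:mono}(iii).

Let $0\le k\le N-2$ and $\eps\in(0,r_*)$, and consider the compact set
\[
E_{k,\eps}=\{y\in S_\delta:\ \sigma_{N-1-k}(y,\rho)\ge\eps\text{ for all }\rho\le\eps\}.
\]
We show that every compact subset $E\subset E_{k,\eps}$ of small enough diameter satisfies the hypotheses of Proposition \ref{prop:entropy}, with $n=N-1$.

Put $Q_x(r)=x+rL_xB_1^+$. There is a constant $C_1\ge1$ such that
\[
Q_y(\rho)\subset Q_x(C_1s)\subset Q_y(C_1^2s)\qquad\text{whenever }s\ge\max(\rho,|x-y|).
\]
Fix $\ell\le\eps$ with $C_1^2\ell\le\min(r_*,\bar r)$. Let $y\in E$, $\rho\le\ell$ and $W=W_{y,\rho}$. Apply Lemma \ref{lem:linear} to $T$ and $g=P(\xi\cdot\nabla W)$. Let $\Pi$ be the image of the resulting plane under $a\mapsto y+\rho L_ya$.

Take $x\in E$ and $\max(\rho,|x-y|)\le s\le\ell$. Write $x=y+\rho L_ya$ with $a\in\R^{N-1}$, and put $t=\cN_x(C_1s)$. Since $PW=0$, we have
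\[
g-Ta=P\big((\xi-a)\cdot\nabla W-tW\big).
\]
Changing variables back to $p=y+\rho L_y\xi$, we obtain
\begin{align*}
\frac{\dist(x,\Pi)^2}{\rho^2}&\le\frac C{\eps^2}\,\frac{\int_{Q_y(\rho)}\big((p-x)\cdot\nabla w-tw\big)^2\,dp}{\int_{Q_y(\rho)}w^2}\\
&\le\frac C{\eps^2}\,\omega_x(C_1s)\,\frac{\int_{Q_x(C_1s)}w^2}{\int_{Q_y(\rho)}w^2}\le\frac C{\eps^2}\Big(\frac s\rho\Big)^{2\kappa}\omega_x(C_1s).
\end{align*}
The last step uses Proposition \ref{prop:doubling} at $y$. This is \eqref{eq:planes} with $\omega(x,s)=C\eps^{-2}\omega_x(C_1s)$. The required bounds on $\omega$ are those of Proposition \ref{prop:mono}(i).

Hence $E_{k,\eps}$ is $k$-rectifiable and $|B_r(E_{k,\eps})|\le C_\eps r^{N-k}$. By Lemma \ref{lem:sigma}, $E_{N-2,\eps}=S_\delta$ for small $\eps$. This proves the rectifiability of $S$ and the Minkowski bound.

It remains to identify $\lambda$. If $N=2$, every blow-up is a function of two variables, so $\lambda$ belongs to \eqref{eq:list}. Let $N\ge3$, and let $y\in S_\delta$ lie outside the $(N-3)$-rectifiable set $\bigcup_jE_{N-3,1/j}$, the union being over large integers $j$. Then $\sigma_2(y,\rho_j)\to0$ along a sequence $\rho_j\to0$. So some blow-up $z$ at $y$ has $a\cdot\nabla z\in\R z$ for all $a$ in an $(N-2)$-dimensional subspace of $\R^{N-1}$. The functions $a\cdot\nabla z$ and $z$ are homogeneous of different degrees, hence $a\cdot\nabla z=0$. Thus $z$ depends only on $\xi_N$ and one other variable, and $\lambda(y)$ belongs to \eqref{eq:list}.
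\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(A)]
Perform the hodograph transform at a point of $\Reg$. If $w\equiv0$, then $U\equiv V$ nearby, and $\cS$ does not meet a neighborhood of the point. Otherwise $w$ vanishes on no open set, and $\cS$ is locally the image of $S$ under the bi-Lipschitz map $y'\mapsto(y',f_u(y'))$. So Theorem \ref{thm:thin} applies. The two-phase points of a compact $K\subset B_1\setminus\Sing$ form a compact subset of $\Reg$, which finitely many such neighborhoods cover. This gives the claims on $\cS$. The claims on $\cB$ follow from $\cB\subset\cS\cup\Sing$ and $\cH^{N-2}(\Sing)=0$.

Near a point of $\Reg\setminus\cB$, the pair $(u,v)$ solves the vectorial Bernoulli problem, and analyticity is standard; see \cite{CSY}. Indeed, on $\{y_N=0\}$ we have
\[
\varphi=\psi,\qquad\Lambda_uF_N(\nabla\varphi)+\Lambda_vF_N(\nabla\psi)=0.
\]
These are the natural boundary conditions of an analytic, strictly convex functional, so they satisfy the complementing condition. Difference quotients give $\varphi,\psi\in C^{2,\alpha}$, and the theory of analytic elliptic systems applies as in \cite{KNS}.
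\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
We compare $U-V$ with $w$ at a point $0\in\cS$. Let $X(y)=(y',y_N+\varphi(y))$. Near $0$, the function $U-V$ vanishes outside the image of $X$, and
\[
(U-V)(X(y))=V\big(X(y)+w(y)e_N\big)-V(X(y)).
\]
So $|U-V|\circ X\le C|w|$. On $B_r^+\cap\{y_N>r/4\}$ we have $|w|\le Cr^{1+\alpha}$. Hence, for small $r$, the vertical segment between these two points lies in $\Omega_v$, and $|U-V|\circ X\ge c|w|$ on this region.

The blow-ups of $w$ are nonzero harmonic functions. By compactness, the region therefore carries a fixed fraction of $\|w\|_{L^2(B_r^+)}$. The theorem now follows from Theorem \ref{thm:thin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:obstacle}]
By \cite{CS}, near a contact point $\partial\Omega_u$ is a $C^{1,1/2}$ graph. On it $|\nabla u|\ge1$, with equality off $\partial\mathcal A$. As in \cite{FSV2}, the Cauchy--Kovalevskaya theorem gives a local one-phase solution with free boundary $\partial\mathcal A$. Let $\varphi$ be its hodograph transform, and let $\psi$ be that of $u$. By \eqref{eq:DF}, the conditions \eqref{eq:thin} hold with $C_0=0$. If $w\equiv0$, there are no branch points nearby. Otherwise the branch points correspond to points of $S$, and Theorem \ref{thm:thin} applies.
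\end{proof}

\subsection{Proof of the estimates on the singular set}

\begin{proof}[Proof of Theorem \ref{thm:main}(B)]
Write $\bu=(u,v)$ and $\bu_{y,\rho}(\xi)=\bu(y+\rho\xi)/\rho$, and fix a compact $K\subset B_1$.

\emph{Step 1: the function $\omega$.} The constraint $u\ge v$ is preserved if both components are composed with the same diffeomorphism, or multiplied by the same positive function. So the usual computation \cite{We} applies to the Weiss energy
\[
\mathcal W(x,r)=\frac{\mathcal F(\bu;B_r(x))}{r^N}-\frac1{r^{N+1}}\int_{\partial B_r(x)}|\bu|^2,
\]
and gives
\[
\partial_r\mathcal W(x,r)=\frac2{r^{N+2}}\int_{\partial B_r(x)}|(p-x)\cdot\nabla\bu-\bu|^2\,d\cH^{N-1}(p).
\]
By (P1), $\mathcal W$ is uniformly bounded for $x\in\Sing\cap K$ and small $r$. Define
\[
\omega(x,s)=\frac1{s^{N+2}}\int_{B_{2s}(x)}|(p-x)\cdot\nabla\bu-\bu|^2\,dp.
\]
For small $\ell$, it follows that $\omega\le C$ and $\int_0^\ell\omega(x,s)\,\frac{ds}s\le C$.

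\emph{Step 2: singular values.} For $y\in\Sing\cap K$, consider the map $T:a\mapsto a\cdot\nabla\bu_{y,\rho}$ from $\R^N$ to $L^2(B_1;\R^2)$. We claim that its singular value $\sigma_{N^*}$ is at least some $c>0$, for all such $y$ and all $\rho\le c$.

Otherwise $\sigma_{N^*}\to0$ along a sequence $(y_j,\rho_j)$ with $\rho_j\to0$. By (P1), a subsequence of $\bu_{y_j,\rho_j}$ converges locally uniformly to a pair $\bu_\infty$, and $0$ is a two-phase point of $\bu_\infty$. This pair is a minimizer. The proof is the same as for one phase \cite[Chapter 6]{Ve}, since gluing two ordered pairs with a common cut-off gives an ordered pair. In $B_1$, the pair $\bu_\infty$ is invariant along a subspace of dimension $N-N^*+1$.

Let $(\Gamma_uG,\Gamma_vG)$ be a blow-up of $\bu_\infty$ at $0$, as in (P2). Then $G$ has the same invariance, so its cross-section is a minimizing cone in dimension $N^*-1$. Hence $G=(x\cdot\nu)^+$. For a suitable small $t$ and all large $j$, the pair $\bu_{y_j,t\rho_j}$ is thus as close as we wish to $(\Gamma_uG,\Gamma_vG)$, uniformly in $B_2$. By the nondegeneracy in (P1), it satisfies the flatness assumption in (P3). So $y_j\in\Reg$, a contradiction.

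\emph{Step 3: the planes.} Apply Lemma \ref{lem:linear} to $T$, with $k=N-N^*$ and $g=\xi\cdot\nabla\bu_{y,\rho}-\bu_{y,\rho}$. Let $\Pi$ be the image of the resulting plane under $a\mapsto y+\rho a$. If $s\ge\max(\rho,|x-y|)$, then $B_\rho(y)\subset B_{2s}(x)$. Therefore
\[
\frac{\dist(x,\Pi)^2}{\rho^2}\le\frac C{\rho^{N+2}}\int_{B_\rho(y)}|(p-x)\cdot\nabla\bu-\bu|^2\,dp\le C\Big(\frac s\rho\Big)^{N+2}\omega(x,s).
\]
So Proposition \ref{prop:entropy} applies, with $n=N$, to the compact subsets of $\Sing\cap K$ of small diameter.
\end{proof}

\section{Sharpness}\label{sec:sharp}

We first solve the hodograph problem near a linear solution that branches. We then use a calibration to show that the resulting pair is a minimizer.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
\emph{Step 1: a solution.} Let $F$ be as in Section \ref{sec:hodo}, so that $R(p):=DF(p)-p=O(|p|^2)$. Let $\alpha=1/4$ and $w_0=\operatorname{Re}(x_1+ix_N)^{3/2}$. Fix $\chi\in C_c^\infty(B_{3/4})$ with $\chi=1$ on $B_{1/2}$. Consider the closed subset $\mathcal X$ of $H^1(B_1^+)^2$ formed by the pairs whose $C^{1,\alpha}(B_{3/4}^+)$ norms are at most $M\eps$.

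Given $(\bar\varphi,\bar\psi)\in\mathcal X$, put $f_1=\chi R(\nabla\bar\varphi)$ and $f_2=\chi R(\nabla\bar\psi)$. Let $m$ and $w$ minimize, respectively,
\[
\int_{B_1^+}\tfrac12|\nabla m|^2+(\Lambda_uf_1+\Lambda_vf_2)\cdot\nabla m,\qquad\int_{B_1^+}\tfrac12|\nabla w|^2+(f_2-f_1)\cdot\nabla w,
\]
subject to $m=0$ and $w=\eps w_0$ on $\partial B_1\cap\{x_N>0\}$, and to $w\ge0$ on $B_1'$. Set $\varphi=m-\Lambda_vw$ and $\psi=m+\Lambda_uw$.

The $C^{0,\alpha}$ norms of $f_1$ and $f_2$ are $O(M^2\eps^2)$. Schauder estimates bound $m$. After subtracting a solution of the Neumann problem and reflecting, $w$ solves the harmonic thin obstacle problem with an obstacle of $C^{1,\alpha}$ norm $O(M^2\eps^2)$. For $\alpha<1/2$, solutions with a $C^{1,\alpha}$ obstacle satisfy local $C^{1,\alpha}$ estimates on each side \cite[Theorem 1]{RS}. Applying this to $w/\eps$, we find that $\varphi$ and $\psi$ have $C^{1,\alpha}(B^+_{3/4})$ norm at most $C\eps$. The constant $C$ does not depend on $M$ as long as $M^2\eps\le1$.

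Choose $M=C$ and then $\eps$ small. The map $(\bar\varphi,\bar\psi)\mapsto(\varphi,\psi)$ sends $\mathcal X$ into itself, and is Lipschitz in $H^1$ with constant $O(M\eps)$. So it has a fixed point. In $B_{1/2}^+$ the fixed point solves the equations of Theorem \ref{thm:thin}, and it satisfies \eqref{eq:thin} with $F_N(\nabla\varphi)=-\Lambda_vq$.

As $\eps\to0$, we have $w/\eps\to w_0$ in $H^1(B_1^+)$, hence in $C^1(\overline{B_{1/2}^+})$. So, for small $\eps$, in $B'_{1/8}$ we have $w>0$ on $\{x_1=\frac1{16}\}$, while $q<0$, and hence $w=0$, on $\{x_1=-\frac1{16}\}$.

Invert the hodograph transform to obtain $U,V$ in $B_{1/4}$, extended by zero below their free boundaries. Since $\partial_NU$ and $\partial_NV$ equal $1+O(\eps)$ on the positivity sets, and $\Lambda_u>\Lambda_v$, the functions $u=\sqrt{\Lambda_u}\,U$ and $v=\sqrt{\Lambda_v}\,V$ satisfy $u\ge v$. Every segment in $B_{1/8}'$ that is parallel to $e_1$ and joins $\{x_1=-\frac1{16}\}$ to $\{x_1=\frac1{16}\}$ contains a boundary point of $\{w>0\}$. Above that point lies a point of $\cB$. So the projection of $\cB$ onto $\R^{N-2}$ contains a ball (a point if $N=2$), and $\cH^{N-2}(\cB)>0$.

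\emph{Step 2: minimality.} For $|x'|\le1/4$ and $0\le t\le1/3$, set
\[
g(x',t)=\nabla U(x',t+\varphi(x',t)),\qquad\Psi(x',t)=2\int_0^tg(x',s)\,ds.
\]
The field $\Psi$ is $C^1$ up to $t=0$, because $|\nabla g|\le Ct^{\alpha-1}$. By \eqref{eq:DF}, $2\sum_{i<N}\partial_ig_i=-\partial_t|g|^2$. Hence, for $\tilde U\in H^1(B_{1/4})$ with $0\le\tilde U\le1/3$,
\[
\diverg\big[\Psi(x',\tilde U)\big]=2g(x',\tilde U)\cdot\nabla\tilde U-|g(x',\tilde U)|^2+|g(x',0)|^2.
\]
Since $1-|g(x',0)|^2=2F_N(\nabla\varphi(x',0))$, it follows that, almost everywhere,
\[
|\nabla\tilde U|^2+\mathbf 1_{\{\tilde U>0\}}\ge\diverg\big[\Psi(x',\tilde U)\big]+2F_N(\nabla\varphi(x',0))\,\mathbf 1_{\{\tilde U>0\}},
\]
with equality for $\tilde U=U$. The analogous inequality holds for $V$ and $\psi$.

Let $(\sqrt{\Lambda_u}\,\tilde U,\sqrt{\Lambda_v}\,\tilde V)$ be a competitor in $B_{1/4}$. Truncating $\tilde U$ and $\tilde V$ at height $1/3$ does not increase the energy, and it preserves the boundary values and the positivity sets. We multiply the two inequalities by $\Lambda_u$ and $\Lambda_v$, add them, and integrate. This shows that the energy of the competitor is at least
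\[
c_0-2\Lambda_u\Lambda_v\int_{B_{1/4}}q(x')\big(\mathbf 1_{\{\tilde U>0\}}-\mathbf 1_{\{\tilde V>0\}}\big)\ge c_0,
\]
where $c_0$ depends only on the boundary values. For $(U,V)$ equality holds throughout, because $wq=0$. So $(u,v)$ is a minimizer in $B_{1/4}$, and a dilation concludes the proof.
\end{proof}

\end{document}
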